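\documentclass[12pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ru}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\tp}{\otimes}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\supp}{supp}
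\DeclareMathOperator{\Spec}{Spec}
\newcommand{\St}{\mathrm{St}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{Quantum conjugacy classes at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We specialize the quantized coordinate ring of a conjugacy class $C$ of a simple complex group at an arbitrary root of unity of odd order $\ell$. The result is a coherent sheaf supported on the closure of a single class of dimension $\dim C$. We identify this class and, for all closed $C$, compute the generic rank. For the non-Levi closed classes of $SO(N)$ we extend Mudrov's presentation by a minimal polynomial and $q$-traces to all non-resonant odd orders. In exceptional types the rank can be less than $\ell^{\dim C}$. As a consequence, the De Concini--Kac--Procesi conjecture fails when $\ell$ is divisible by a bad prime.
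\end{abstract}

\section{Introduction}

This paper extends the main theorem of Mudrov's work \cite{M3} on closed conjugacy classes of $SO(N)$ with non-Levi stabilizers. That theorem has two parts. First, the image of the quantized coordinate ring of the group in the endomorphisms of a suitable highest weight module is a flat deformation of the coordinate ring of the class. Second, this image is defined by a polynomial equation on the quantum coordinate matrix and by the values of $q$-traces. The deformation parameter is formal, so the theorem describes an infinitesimal neighbourhood of $q=1$. The other closed classes of the classical groups are treated in \cite{M1,M2,AM}; see also \cite{EEM} for Levi stabilizers. In the later papers \cite{M4,Hos} the parameter $q$ may be a number, but not a root of unity.

We prove a version of the theorem at roots of unity $\ve$ of odd order $\ell\geqslant 1$. Throughout, {\em odd} includes the usual requirement that $\ell$ be prime to $3$ in type $G_2$. At such a point the quantized coordinate ring $\C_\ve[G]$ is finite over a central copy of $\C[G]$, so its quotients are coherent sheaves on $G$. The classical limit is the case $\ell=1$.

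Let $G$ be simple and simply connected, and let $C$ be the class of an element with Jordan decomposition $su$. We attach to $C$ an irreducible highest weight module $M$, and we denote by $A$ the image of $\C_q[G]$ in $\End(M)$. Theorem \ref{main} states that every specialization $A_\ve$ is supported on the closure of one conjugacy class $C_\ve$, and that
$$
\dim C_\ve=\dim C,\qquad \mbox{generic length of }A_\ve=\kappa\,\ell^{\dim C}.
$$
The class $C_\ve$ is determined through the Springer correspondence, and it lies in the Lusztig stratum of $C$. If the semisimple part of $C_\ve$ is $s^\ell$ and has the same centralizer as $s$, then $\kappa=1$. Our main interest is in the resonant case, where the centralizer grows and a closed class turns into a non-closed one. For closed $C$ we find $C_\ve$ and $\kappa$ explicitly for all odd $\ell$.

The second part of Mudrov's theorem is extended in Theorem \ref{relations}. For his classes of $SO(N)$, the minimal polynomial and the $q$-traces generate the annihilator of $M$ at every odd order $\ell$ for which distinct eigenvalues have distinct $\ell$-th powers. This condition cannot be dropped.

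The number $\kappa$ need not be an integer. For example, $E_8$ has a closed class of dimension $200$ with stabilizer of type $2A_4$. When $5$ divides $\ell$, its quantization lives on the unipotent class $A_4+A_3$, and $\kappa=1/25$. De Concini, Kac and Procesi \cite{DKP} conjectured that $\ell^{\frac12\dim C}$ divides the dimension of every irreducible module over a class $C$. The conjecture is stated for all odd $\ell$, see \cite[Conjecture 1]{CS}. Sevostyanov \cite{Se} proved it under arithmetic restrictions on $\ell$; for earlier cases see \cite{CCC,Kr}. Corollary \ref{counter} shows that it is false for every odd $\ell$ divisible by a bad prime. We know of no earlier counterexample.

The proof does not use singular vectors in explicit form. We compute the character of $M$ by the decomposition technique of Losev \cite{Lo}. Then we realize $A$, up to torsion, as a module induced from the quantum Borel subgroup, and compute its cycle by the Riemann--Roch theorem. This step is modelled on the dimension formula of Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}, whose methods were carried over to quantum groups in \cite{BK}. The modular counterpart of our specialization is Premet's reduction of primitive quotients modulo a large prime \cite{P1}. For highest weight modules, Futorny and Liu \cite{FL} relate the Gelfand--Kirillov dimension to the growth of dimensions as $\ell\to\infty$. Our formulas are exact for each $\ell$.

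We do not treat even orders, and we give defining relations only for closed orthogonal classes. In the resonant case, and for non-closed classes, we determine the support and the generic length of $A_\ve$, but not its structure along the boundary of $C_\ve$.

\section{Classical conjugacy classes}

Let $G$ be a simply connected simple complex group with a maximal torus $T$ and a Borel subgroup $B=TB_u$. We write $R\supset R^+$ for the roots, $W$ for the Weyl group, and $Q\subset P\subset\h^*$ for the root and weight lattices. Put $r=|R^+|$ and $Q^+=\Z_{\geqslant0}R^+$. Short roots have $(\al,\al)=2$. For $\beta\in Q$ and $z\in\C^\times$, the point $z^\beta\in T$ is defined by $\nu(z^\beta)=z^{(\nu,\beta)}$, $\nu\in P$.

For a connected reductive subgroup $K\supset T$ we use the notation $\kk$, $R_K$, $R_K^+=R_K\cap R^+$, $W_K$, $\rho_K$. The nilpotent cone of $\kk$ is $\Nc_K$. We embed $\C[P]$ in $\C[\![\h]\!]$, and $\lt$ stands for the lowest non-zero homogeneous term.

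\subsection{Cycles}

The {\em cycle} of a coherent sheaf is the sum of the components of maximal dimension of its support, each taken with the length of the sheaf at its generic point.

Let $\mathcal H_K$ be the product of the $K$-equivariant Borel--Moore homology groups of $\Nc_K$ with complex coefficients. We grade it by complex codimension. The classes $[\overline O]$ of the orbit closures are linearly independent, because there are finitely many orbits and none has odd equivariant homology. The equivariant cohomology of the Springer resolution is $\C[\h]$. Direct image therefore gives a map
$$
\si_K\colon\C[\![\h]\!]\to\mathcal H_K ,
$$
which preserves degrees and is linear over the $W_K$-invariants.

For $\nu\in P$, let $[\nu]$ be the derived direct image of the line bundle of weight $\nu$ on the resolution. It is an element of the Grothendieck group of equivariant coherent sheaves on $\Nc_K$. The equivariant Riemann--Roch theorem \cite{EG} provides a homomorphism $\tau$ from this group to $\mathcal H_K$ such that
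\begin{equation}\label{RR}
\tau([\nu])=\si_K(e^\nu),\qquad \tau(\Fc\tp V)=\tau(\Fc)\ch V,\qquad \lt\tau(\Fc)=\mbox{cycle of }\Fc
\end{equation}
for a non-zero sheaf $\Fc$ and a $K$-module $V$. Here we have divided the usual map by the Todd class of the resolution, which is an invertible $W_K$-invariant series.

An element of the Grothendieck group is determined by the multiplicities of the irreducible $K$-modules in its global sections \cite{Be}. The multiplicity of $V$ in $[\nu]$ is the weight multiplicity $\dim V[\nu]$. In particular,
\begin{equation}\label{inv}
\si_K(wf)=\si_K(f),\qquad w\in W_K .
\end{equation}

Suppose that $K$ is the centralizer of $t\in T$. Let $F_t\subset G$ be the closed set of elements whose semisimple part is conjugate to $t$. Then $F_t\simeq G\times^K\Nc_K$ has dimension $2r$, and the map $G\times^BtB_u\to F_t$ is induced from the Springer resolution of $\Nc_K$. We thus identify classes in $F_t$ with orbits in $\Nc_K$, and $G$-equivariant sheaves on $F_t$ with $K$-equivariant sheaves on $\Nc_K$.

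We need two facts about a class $C'\subset F_t$, see \cite{Jo1,Ho}. All components of $C'\cap tB_u$ have dimension $\frac12\dim C'$. The classes of their closures in $H^*_T(tB_u)=\C[\h]$ span the Springer representation of $W_K$ attached to $C'$, which is irreducible.

\subsection{Admissible weights}

All weights in this subsection are rational. For a weight $\xi$ put $R_\xi=\{\al\in R_K\mid(\xi,\al^\vee)\in\Z\}$, and let $W_\xi$ be the Weyl group of $R_\xi$. Let $\Delta(\xi)$ and $\mathsf L(\xi)$ be the Verma module and the irreducible module of $\kk$ with highest weight $\xi-\rho_K$. The {\em numerator} of a subquotient $Z$ of $\Delta(\xi)$ is
$$
e^{\rho_K-\xi}\ch Z\prod_{\al\in R_K^+}(1-e^{-\al})\in\Z[Q].
$$
We denote the numerator of $\mathsf L(\xi)$ by $n_\xi$. The Gelfand--Kirillov dimension of $Z$ is $|R_K^+|$ minus the order of vanishing of its numerator. Our reference for translation functors and Harish-Chandra bimodules is \cite{Ja}.

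\begin{lemma}\label{bimodule}
Suppose that $(\xi,\al)\geqslant0$ for all $\al\in R_\xi\cap R^+$. Let $Z$ be a subquotient of $\Delta(\xi)$ with numerator $n$, and let $\mathcal L$ be the bimodule of $\kk$-finite linear maps $\Delta(\xi)\to Z$. Then $\si_K(n)=\tau(\mathrm{gr}\,\mathcal L)$. If $Z=\mathsf L(\xi)$, then $\mathcal L=U(\kk)/\Ann\mathsf L(\xi)$.
\end{lemma}
\begin{proof}
Write $n=\sum a_\nu e^\nu$. The module $\Delta(\xi)$ is projective in category O. Hence the multiplicity of $V$ in $\mathcal L$ is $\dim\Hom(V\tp\Delta(\xi),Z)=\sum a_\nu\dim V[\nu]$, and $[\mathrm{gr}\,\mathcal L]=\sum a_\nu[\nu]$. The last assertion follows from projectivity as well, since $U(\kk)$ maps onto the $\kk$-finite endomorphisms of a Verma module.
\end{proof}

\begin{definition}
Let $C$ be the class of $su$, where $s\in T$ has centralizer $K$ and $\log u$ lies in the orbit $O\subset\Nc_K$. A rational weight $\xi$ is {\em admissible} for $C$ if $(\xi,\al)\geqslant0$ for all $\al\in R_K^+$ and the cycle of $\mathrm{gr}\bigl(U(\kk)/\Ann\mathsf L(\xi)\bigr)$ is $[\overline O]$.
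\end{definition}

By Lemma \ref{bimodule}, the second condition means $\lt\si_K(n_\xi)=[\overline O]$. For a closed class, the admissible weights are the rational points of $\rho_K+R_K^\perp$. Admissible weights exist for every class. Indeed, the unipotent ideal attached to $O$ in \cite{LMM} has cycle $[\overline O]$; it is maximal and has rational infinitesimal character by \cite{LMM,MM}.

We shall have to apply to $n_\xi$ the map $\si_{K'}$ of a different group $K'\supset T$.

\begin{propn}\label{oneorbit}
Let $\xi$ be admissible and let $b$ be the order of vanishing of $n_\xi$. Suppose that
$R_\xi=\{\al\in R_{K'}\mid(\xi',\al^\vee)\in\Z\}$ for some weight $\xi'$. Then there are an orbit $O'\subset\Nc_{K'}$ of codimension $2b$ and a number $\kappa$ such that
$$
\si_{K'}(n_\xi)=\kappa\,[\overline{O'}]+\mbox{terms of higher degree}.
$$
\end{propn}
\begin{proof}
Let $y$ be the longest element of the stabilizer of $\xi$ in $W_\xi$. Take $\zeta\in\xi+P$ strictly positive on $R_\xi\cap R^+$. The subquotient $\mathsf L(y\zeta)$ of $\Delta(\zeta)$ has numerator
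$$
n(\zeta)=\sum_{w\in W_\xi}a_we^{w\zeta-\zeta},
$$
where the integers $a_w$ depend only on $y$ and on the Coxeter group $W_\xi$, \cite{So}. Translation onto the walls takes $\mathsf L(y\zeta)$ to $\mathsf L(\xi)$ and preserves its Gelfand--Kirillov dimension. Thus $n_\xi=n(\xi)$, and $n(\zeta)$ has order $b$. The homogeneous components of $n(\zeta)$ are polynomial in $\zeta$, so $b$ is its order for generic $\zeta\in\h^*$.

Now take $\zeta\in\xi'+P$ strictly positive on $R_\xi\cap R^+$. Such weights are Zariski dense. By \cite{So} again, $n(\zeta)$ is the numerator of the $\kk'$-module $\mathsf L(y\zeta)$. These modules are related by translation equivalences. Hence the order of $n(\zeta)$ is the same for all of them, so it equals $b$, and their annihilators have the same associated variety. This variety is the closure of one orbit $O'$, \cite{Jo2}. Its dimension is twice the Gelfand--Kirillov dimension of the module \cite{Ja}, so its codimension is $2b$. The bimodule of Lemma \ref{bimodule} is supported on $\overline{O'}$. Therefore $\si_{K'}(n(\zeta))$ lies in $\C[\overline{O'}]$ modulo higher terms. By density this holds for all $\zeta$, including $\zeta=\xi$.
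\end{proof}

\subsection{The centralizers of $s$ and $s^\ell$}

Let $\ell$ be odd, and let $K\subset K'$ be the centralizers of $s$ and $s^\ell$. Let $L$ be the smallest Levi subgroup of $K'$ containing $K$. The image of $s$ in each adjoint simple factor of $L$ has a semisimple centralizer. By the theorem of Borel and de Siebenthal, its order $p$ is a coefficient of the highest root. Since $p$ divides $\ell$, it is $1$, $3$ or $5$. So either $L=K$, or exactly one simple factor of $L$ is not contained in $K$. In the second case the factor and its intersection with $K$ occur in the following table.
$$
\begin{array}{c|c|c|c|c|c|c}
\mbox{factor}&\mbox{part in }K&p&O_0&\dim O_0&\gm&a\\ \hline
F_4&A_2+\tilde A_2&3&\tilde A_2+A_1&36&\rho/3&3\\
E_6&3A_2&3&2A_2+A_1&54&\rho/3&3\\
E_7&A_5+A_2&3&2A_2+A_1&90&\rho/3&3\\
E_8&E_6+A_2&3&2A_2+A_1&162&(\rho+2\varpi_8)/3&3\\
E_8&A_8&3&2A_2+2A_1&168&\rho/3&9\\
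E_8&2A_4&5&A_4+A_3&200&\rho/5&5
\end{array}
$$
In particular, $L=K$ when $\ell$ is prime to the bad primes of $G$.

In the table, $O_0$ is a rigid nilpotent orbit of the factor and $\gm$ is the infinitesimal character of its unipotent ideal. These entries are taken from \cite[Table D.1]{LMM}; see also \cite{P2}. The integral root system of $\gm$ has the type given in the second column, and the number of its roots is the codimension of $O_0$ in the nilpotent cone. Taking this system for $R_K$, we have put
$$
a=\prod_{\al\in R_K^+}\frac{(\gm,\al)}{(\rho_K,\al)} .
$$
For example, $E_8$ has $7,6,4,2,1$ roots of heights $5,10,15,20,25$. So in the last row
$a=2^6\,3^4\,4^2\,5/(2^3\,3^2\,4)^2=5$.

For an orbit $O_0\subset\Nc_L$, choose a parabolic subgroup $\mathsf P\subset K'$ with Levi factor $L$ and nilradical $\mathfrak u$. The map $K'\times^{\mathsf P}(\overline{O_0}+\mathfrak u)\to\Nc_{K'}$ is generically finite onto the closure of the induced orbit \cite{LuS}. We denote its degree by $\delta$.

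\begin{propn}\label{kappa}
Let $\xi$ be admissible for $C$. If $L=K$, put $O_0=O$ and $a=1$. If $L\neq K$, assume that $C$ is closed and take $O_0$ and $a$ from the table. Let $O'$ be induced from $O_0$. Then
$$
\lt\si_{K'}(n_\xi)=\frac{\delta}{a^2}\,[\overline{O'}].
$$
\end{propn}
\begin{proof}
We first show that $\lt\si_L(n_\xi)=a^{-2}[\overline{O_0}]$. For $L=K$ this is admissibility. Let $L\ne K$, and extend $\gm$ by $\rho$ on the other simple factors. By (\ref{inv}) we may assume that $R_K$ is the integral root system of $\gm$ in $R_L$. Put $\Sigma_\zeta=\sum_{w\in W_K}\det(w)e^{w\zeta}$. Then $n_\xi=e^{-\xi}\Sigma_\xi$. The irreducible module of $\mathrm{Lie}\,L$ with the dominant regular parameter $\gm$ has numerator $e^{-\gm}\Sigma_\gm$. Averaging over $W_K$ and using (\ref{inv}), we get
$$
\si_L(e^{-\zeta}\Sigma_\zeta)=|W_K|^{-1}\si_L(\Sigma_\zeta\Sigma_{-\zeta}),\qquad
\Sigma_\zeta=\prod_{\al\in R_K^+}\frac{(\zeta,\al)}{(\rho_K,\al)}\,\al+\mbox{higher terms}.
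$$
So the components of degree less than $|R_K|$ vanish for all $\zeta$. The component of degree $|R_K|$ for $\zeta=\gm$ is $a^2$ times the one for $\zeta=\xi$. For $\zeta=\gm$ it equals $[\overline{O_0}]$, by Lemma \ref{bimodule}. This proves the claim.

By (\ref{inv}) we may assume that $\mathsf P$ contains $B\cap K'$. The Springer resolution of $\Nc_{K'}$ then factors through $K'\times^{\mathsf P}(\Nc_L+\mathfrak u)$, whose equivariant homology is $\mathcal H_L$. Hence $\si_{K'}$ is $\si_L$ followed by a direct image map. This map preserves degrees and sends $[\overline{O_0}]$ to $\delta[\overline{O'}]$.
\end{proof}

\section{Quantum groups and the quantum coordinate matrix}

Let $U_q(\g)$ be the quantum group with generators $e_\al$, $f_\al$ for simple $\al$ and $k_\nu=q^{h_\nu}$ for $\nu\in P$. We use the comultiplication of \cite{M3}:
$$
\Delta(e_\al)=e_\al\tp1+k_\al\tp e_\al,\qquad \Delta(f_\al)=f_\al\tp k_\al^{-1}+1\tp f_\al .
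$$
Lusztig's automorphisms define root vectors for all $\al\in R^+$. Put $q_\al=q^{(\al,\al)/2}$, $\bar e_\al=(q_\al-q_\al^{-1})e_\al$ and $\bar f_\al=(q_\al-q_\al^{-1})f_\al$. The ordered monomials in $\bar f_\al$, $k_\nu$, $\bar e_\al$ span a $\C[q^{\pm1}]$-form $\U=\U^-\U^0\U^+$. Let $\ve$ be a root of unity of odd order $\ell$. The fibre $\U_\ve$ is commutative for $\ell=1$, and it is the De Concini--Kac algebra for $\ell>1$. It is free of rank $\ell^{\dim G}$ over the central subalgebra $Z_0$ generated by the $\bar e_\al^\ell$, $\bar f_\al^\ell$, $k_\nu^\ell$, \cite{DKP}.

By $G_q$- and $B_q$-modules we mean integrable modules of type 1 over Lusztig's divided power form and over its positive Borel subalgebra. Let $\C_q[G]$ be the reflection equation algebra over $\C[q^{\pm1}]$. It is spanned by the matrix coefficients of $G_q$-modules, and $G_q$ acts on it by conjugation. We use the following facts from \cite{BR,DL,DKP}.

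\begin{itemize}
\item[(F1)] The algebra $\C_q[G]$ is Noetherian and free over $\C[q^{\pm1}]$. It embeds in $\U$, equivariantly for the adjoint action, so that the coordinate matrix of a module $V$ becomes $\Q_V=(\pi_V\tp\mathrm{id})(\Ru_{21}\Ru)$. The image contains $k_{-2\nu}$ for all dominant $\nu$. Together with $\U^0$ it generates the quantum group, both for generic $q$ and for $\ell>1$.

\item[(F2)] The quantum Frobenius map embeds $\C[G]$ in the centre of $\C_\ve[G]$, and $\C_\ve[G]$ is free over it of rank $\ell^{\dim G}$. The resulting map $\C[G]\to Z_0$ is the pull-back along the unramified covering of the big cell by $\Spec Z_0$ defined in \cite{DKP}. For $c\in T$, this covering maps the locus $\bar e_\al^\ell=0$, $k_\nu^\ell=\nu(c)$ isomorphically onto $c^2B_u$.
\end{itemize}

It follows that the completion of $\C_\ve[G]$ at a point of the big cell is isomorphic to the completion of $\U_\ve$ at any point above it. Indeed, the two are free of the same rank over the same ring. The map between them is onto by (F1), because $k_\nu$ is a monomial in $k_\nu^2$ and $k_\nu^\ell$.

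We also note that an invariant right ideal of $\C_q[G]$ is two-sided. This follows from the identities $(\mathrm{id}\tp\Delta)\Q=\Ru_{21}\Q_{13}\Ru_{12}$ and $uv=\sum\mathrm{ad}(u_{(1)})(v)\,u_{(2)}$.

Let $\Ind$ be the induction functor from $B_q$ to $G_q$. We need the following results from \cite{Lu1,APW,AW,AK}.

\begin{itemize}
\item[(F3)] Over a field or a discrete valuation ring containing $\C$, the functors $R^i\Ind$ preserve finite modules and vanish for $i$ beyond a fixed bound. They satisfy the tensor identity and commute with flat base change. On modules over the residue field they agree with the functors defined over that field.

\item[(F4)] At $q=\ve$, the irreducible $G_\ve$-modules with restricted highest weights form a complete list of irreducible modules over the small quantum group. Every irreducible $G_\ve$-module is the tensor product of one of them and a Frobenius pull-back. Let $\St$ be the Steinberg module. For a $B$-module $Y$ there are natural isomorphisms
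$$
R^i\Ind\bigl(\mathrm{Fr}^*Y\tp\C_{-(\ell-1)\rho}\bigr)\simeq\mathrm{Fr}^*\bigl(R^i\Ind_B^GY\bigr)\tp\St .
$$
\end{itemize}

We say that a highest weight module has {\em parameter} $x\in T$ if $k_{2\nu}$ acts on its highest vector by $\nu(x)q^{-2(\rho,\nu)}$. Let $y$ be a vector killed by all $\bar e_\al$, and let $w\in V$ have weight $\nu$. The triangular form of $\Ru$ gives
\begin{equation}\label{triang}
\Q_V(w\tp y)=w\tp k_{2\nu}y+\mbox{terms with first factor of weight}>\nu .
\end{equation}
Hence the central element $\Tr_q\Q_V=\Tr(k_{2\rho}\Q_V)$ acts on a module with parameter $x$ by $(\ch V)(x)$. So highest weight modules with the same central character have $W$-conjugate parameters.

Let $q$ be generic and let $V$ be irreducible with highest weight $\omega$. Take the tensor product of $V$ and a module with parameter $x$. On a highest weight subquotient with parameter $xq^{2\nu}$, the operator $\Q_V$ is the scalar
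\begin{equation}\label{eigen}
\nu(x)\,q^{(\nu,\nu)-(\omega,\omega+2\rho)} .
\end{equation}
This follows from Drinfeld's expression of $\Ru_{21}\Ru$ through the Casimir element, cf. \cite{M1}.

Now let $\ell>1$ and $t\in T$. A {\em module at $t$} is a finite-dimensional $Q$-graded $\U_\ve$-module supported at one point of $\Spec Z_0$ above $t$. Every irreducible module supported there admits a grading and has a highest vector. Twisting by Lusztig's automorphisms turns a module $Y$ at $t$ into a module $Y^w$ at $wt$ with character $w(\ch Y)$. The use of such twists in the next lemma follows \cite{AJS}.

\begin{lemma}\label{twist}
Let $K'$ be the centralizer of $t$, and let $E$ be an irreducible module at $t$ with parameter $x$.
\begin{enumerate}
\item[(a)] If $wR_{K'}^+\subset R^+$, then $E^w$ has parameter $wx$.
\item[(b)] The dimension of $E$ is divisible by $\ell^{|R^+\setminus R_{K'}|}$.
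\item[(c)] If an invariant ideal of $\C_\ve[G]$ kills a module $Y$ at $t$, then it kills $Y^w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\al$ be a simple root with $\al(t)\ne1$. Then $k_\al^{2\ell}\ne1$ on $E$, so all composition factors of $E$ over the subalgebra generated by $e_\al,f_\al,k_\al$ are strings of length $\ell$. If $v$ is the highest vector of $E$, then $f_\al^{\ell-1}v$ is that of $E^{s_\al}$, and its parameter is $s_\al x$. Applying this along a reduced word for $w$ proves (a).

The strings also show that $\ch E$ is divisible by $1+e^{-\al}+\dots+e^{-(\ell-1)\al}$. By twisting, this holds for all $\al\in R^+\setminus R_{K'}$. These factors are pairwise coprime in $\Z[Q]$, which gives (b).

For (c), let $\mathsf T_\al$ be Lusztig's operator on $G_q$-modules. The action of $\C_q[G]$ on finite-dimensional modules is equivariant, so it commutes with $\mathsf T_\al$. The formula for $\mathsf T_\al$ on a tensor product \cite[5.3.4]{Lu1} then expresses the image of $g\in\C_q[G]$ under the corresponding automorphism as a finite sum $\sum g_ju_j$. Here $u_j\in\U$, and the $g_j$ lie in the $G_q$-submodule generated by $g$. This identity specializes to $q=\ve$.
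\end{proof}

\section{The module $M$}

Fix $s\in T$ with centralizer $K$, a square root $\sqrt s\in T$, and a rational weight $\xi$. Choose an even integer $m>0$ with $m\xi\in Q$. Put
$$
q=z^m,\qquad \F=\C(z),\qquad x=s\,q^{2\xi}.
$$
Let $\la$ be the weight $k_\nu\mapsto\nu(\sqrt s)\,q^{(\xi-\rho,\nu)}$. We denote by $\hat M$ the Verma module over $\F$ with highest weight $\la$, and by $M=M(s,\xi)$ its irreducible quotient. Both have parameter $x$. We grade them so that the highest vector $v$ has degree zero.

\subsection{The character}

\begin{propn}\label{char}
The character of $M$ is $\ n_\xi\prod_{\al\in R^+}(1-e^{-\al})^{-1}$.
\end{propn}
\begin{proof}
Put $q=e^\hbar$. Let $\widehat U$ be the completion of $\U$ at the maximal ideal generated by $q-1$, the $\bar e_\al$, the $\bar f_\al$ and the $k_\nu-\nu(\sqrt s)$. It is a $T$-equivariant flat deformation of a ring of formal power series. Write $\{g,g'\}=\hbar^{-1}[g,g']$ and $H_\nu=\log\bigl(k_\nu/\nu(\sqrt s)\bigr)$. Then $\{H_\nu,g\}=(\nu,\beta)g$ for $g$ of weight $\beta$, and $\{\bar e_\al,\bar f_\al\}$ is an invertible scalar times $k_\al-k_\al^{-1}$.

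At the closed point, the Poisson form is therefore non-degenerate on the span of the $\bar e_\al,\bar f_\al$ with $\al\notin R_K$. The remaining generators span its kernel, which is a Lie algebra. The $H_\nu$ span a self-centralizing toral subalgebra of it. The roots are $R_K$; each has multiplicity one and belongs to an $\mathfrak{sl}(2)$-triple. So this Lie algebra is $\kk$.

We apply the quantum Darboux--Weinstein theorem \cite[Section 2]{Lo}, making all choices $T$-homogeneous. It gives $\widehat U=\mathcal W\,\widehat\tp\,\mathcal S$. Here $\mathcal W$ is the completed Weyl algebra on generators $y_{\pm\al}$ of weights $\pm\al$, $\al\in R^+\setminus R_K$, with $[y_\al,y_{-\al}]=\hbar$. The algebra $\mathcal S$ is its centralizer. The maximal ideal $\s\subset\mathcal S$ is a Lie algebra under $\{\,,\}$, and it maps onto $\kk$ with the pro-nilpotent kernel $\s^2+\C\hbar$.

By Levi's theorem, applied successively to the quotients $\s/\s^j$, there is a $T$-equivariant Lie algebra section $\iota\colon[\kk,\kk]\to\s$. We extend it to the centre of $\kk$ by
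\begin{equation}\label{centre}
\iota(h_\nu)=H_\nu+\sum_{\al\in R^+\setminus R_K}(\nu,\al)\,y_{-\al}y_\al+\hbar(\rho-\rho_K,\nu),\qquad \nu\perp R_K .
\end{equation}
These elements commute with $\mathcal W$ and with $\iota([\kk,\kk])$. The ordered monomials in the $y_{\pm\al}$ and in a basis of $\iota(\kk)$ form a topological basis of $\widehat U$. We put the factors of negative weight on the left and those of positive weight on the right.

Let $Z$ be a $\kk$-module with highest weight $\eta-\rho_K$. Form $\tilde Z=\C[y_{-\al}]\tp Z\tp\C(\!(\hbar)\!)$. Let $y_\al$ act on it as $\hbar\,\partial/\partial y_{-\al}$, and let $\iota(g)$ act as $\hbar g$. Every $T$-homogeneous element of $\widehat U$ then acts on $\tilde Z$. Indeed, on a given weight space only finitely many products of root factors contribute, and a Cartan monomial of degree $j$ contributes $O(\hbar^j)$. The action is continuous and the weight spaces are finite-dimensional. Hence $U_q(\g)$ has the same submodules in $\tilde Z$ as the algebra generated by the $y_{\pm\al}$ and $\kk$. In particular, $\tilde Z$ is a highest weight module, and it is irreducible if $Z$ is.

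The parameter of $\tilde Z$ has the form $se^{2\hbar\zeta}$, where $\zeta\in\h^*[\![\hbar]\!]$ has coefficients polynomial in $\eta$. It remains to show that $\zeta=\eta$. By (\ref{centre}), they agree on the centre of $\kk$. Let $\al$ be a simple root of $K$, let $(\eta,\al^\vee)=j$ be a positive integer, and let $Z=\Delta(\eta)$. Then $\tilde Z$ has a singular vector of degree $-j\al$. Comparing central characters gives $\zeta-j\al\in W\zeta$. So $\zeta$ and $\zeta-j\al$ have the same square, that is, $(\zeta,\al^\vee)=j$. Thus $(\zeta-\eta,\al^\vee)$ vanishes on infinitely many parallel hyperplanes, and so it vanishes identically. Taking $Z=\mathsf L(\xi)$ we obtain $\tilde Z\simeq M\tp_\F\C(\!(\hbar)\!)$.
\end{proof}

\subsection{A lattice in $M$}

From now on $\xi$ is admissible for a class $C$. Let $b$ be the order of $n_\xi$ and put $d=r-b$.

\begin{definition}
The {\em quantum conjugacy class} $A$ is the image of $\C_q[G]\tp_{\C[q^{\pm1}]}\C[z^{\pm1}]$ in $\End(M)$.
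\end{definition}

This is a $G_q$-module algebra. It is torsion free, hence flat, over $\C[z^{\pm1}]$.

Fix a point $z_0$ such that $\ve=z_0^m$ is a root of unity of odd order $\ell$. Put $t=x(z_0)^\ell$, and let $K'$ be the centralizer of $t$. Let $D$ be the local ring of $\C[z]$ at $z_0$, with uniformizer $\pi$. We write $\Oc=\C_q[G]\tp D$, and $Y_\ve=Y/\pi Y$ for a $D$-module $Y$. In particular, $A_\ve$ is the fibre of $A$ at $z_0$.

We shall use the Brauer--Nesbitt argument in two forms. If $Y$ is torsion free and $\pi^jY\subset Y'\subset Y$, then $Y_\ve$ and $Y'_\ve$ have finite filtrations with the same factors, up to order. The same is true of the kernel and the cokernel of $\pi$ on a module killed by $\pi^j$.

Put $X=\Oc v\subset M$, and define $\hat X\subset\hat M$ in the same way. The map $g\mapsto gv$ intertwines the adjoint action of the Borel subalgebra with its action on $M\tp\F_{-\la}$. So $X$ and $\hat X$ are $B_q$-equivariant $\Oc$-modules. They coincide with the lattices generated by $v$ over $\U^-_D$. By the Nakayama lemma it suffices to check this modulo $\pi$ in each degree, where it follows from (F1) for $\ell>1$ and from (F2) for $\ell=1$.

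By (F2), $X_\ve$ is a finite module over $\C[tB_u]$. This is a polynomial ring with generators of weights $-\ell\al$, $\al\in R^+$. Proposition \ref{char} gives
\begin{equation}\label{Kpoly}
\ch X_\ve=n_\xi\,e^{-(\ell-1)\rho}\ch\St\cdot\ch\C[tB_u].
\end{equation}

The next proof adapts the equidimensionality argument of Gabber and Kashiwara.

\begin{lemma}\label{pure}
All components of $\supp X_\ve$ have dimension $d$. The polynomial $\lt n_\xi$ is a linear combination of their $T$-equivariant classes.
\end{lemma}
\begin{proof}
For a graded module over a polynomial ring, the lowest term of the numerator of the character is the equivariant class of the cycle. So by (\ref{Kpoly}) the support has dimension $d$, and the second assertion holds. We must exclude smaller components.

The algebras $\U^-_\F$ and $\U^-_\ve$ are connected graded iterated Ore extensions. Hence they are Auslander regular and Cohen--Macaulay of dimension $r$, \cite{LS}. Call a module pure if all its non-zero submodules have dimension $d$. Let $Y$ be a finitely generated graded module of dimension $d$ over either algebra. By \cite{Le}, the groups $\Ext^i(Y,\U^-)$ vanish for $i<b$, the module $Y^\vee=\Ext^b(Y,\U^-)$ is pure, and $Y$ embeds in $Y^{\vee\vee}$ if $Y$ is pure.

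The module $M$ is pure. To see this, let $M'$ be its largest $\U^-_\F$-submodule of dimension less than $d$; it is graded. For a finite-dimensional $G_q$-submodule $V\subset\Oc\tp\F$, the space $VM'$ is a $\U^-_\F$-submodule and a quotient of $V\tp M'$. So it lies in $M'$. By (F1), $M'$ is a $U_q(\g)$-submodule, and hence zero.

Choose a finitely generated graded $\U^-_D$-lattice $Y\subset M^\vee$, and put $X'=\Ext^b(Y,\U^-_D)$. The module $Y_\ve$ has dimension $d$. The long exact sequence of multiplication by $\pi$ shows that $X'$ is a lattice in $M^{\vee\vee}$ and that $X'_\ve\subset(Y_\ve)^\vee$. So the submodule $(X'\cap M)_\ve$ of $X'_\ve$ is pure, and its support has no small components. The lattices $X'\cap M$ and $X$ are commensurable, so their fibres have the same support.
\end{proof}

\subsection{The algebra $A$ as an induced module}

By the tensor identity, each $R^i\Ind X$ is a $G_q$-equivariant $\Oc$-module. It is finitely generated. Indeed, $X$ has a resolution by modules $\Oc\tp Y$ with $Y$ a finite free $B_q$-module, we have $R^i\Ind(\Oc\tp Y)=\Oc\tp R^i\Ind Y$, and (F1) and (F3) apply.

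Frobenius reciprocity gives a map $\Oc\to\Ind X$. Its kernel is the largest $G_q$-submodule that kills $v$, which is the annihilator of $M$. So $A\tp D$ embeds in $\Ind X$.

\begin{lemma}\label{generic}
The modules $\Ind X/(A\tp D)$ and $R^i\Ind X$, $i>0$, are killed by a power of $\pi$.
\end{lemma}
\begin{proof}
These modules are finitely generated, so it suffices to show that they vanish over $\F$. Consider the category of $U_q(\g)$-modules with weights in $\la+P$ on which $\U^+$ acts locally finitely. If $\la+\nu$ and $\la$ give the same central character, then $\nu=w\xi-\xi$ for some $w\in W_K$. Since $\xi$ is dominant for $K$, such a $\nu$ is not in $Q^+\setminus\{0\}$. Hence $\hat M$ is projective in this category, and so is $V\tp\hat M$ for finite-dimensional $V$. For every object $Y$ we have
$$
\Hom_{G_q}\bigl(V,R^i\Ind(Y\tp\F_{-\la})\bigr)=\Ext^i(V\tp\hat M,Y).
$$
So the higher derived functors vanish, and $\Ind\hat X\to\Ind X$ is onto over $\F$.

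It remains to see that $\Oc\to\Ind\hat X$ is onto over $\F$, cf. \cite{JL}. This statement does not depend on $z_0$, so take $z_0=1$. Then $(\Ind\hat X)_\ve$ embeds in $\Ind_B^G\C[sB_u]$. The latter equals $\C[F_s]$ because the nilpotent cone is normal. So our map is onto modulo $\pi$. At $z_0=1$ the $G_q$-modules split into isotypic components, and those of $\Ind\hat X$ are finite over $D$ by Frobenius reciprocity. The Nakayama lemma completes the proof.
\end{proof}

\section{The Riemann--Roch formula at a root of unity}

Let $\mathcal C$ be the category of $G_\ve$-equivariant finite $\C[G]$-modules whose support lies in $F_t$. The small quantum group acts on its objects $\C[G]$-linearly. Filter an object by the powers of the ideal of $F_t$, and then by the socle series over the small quantum group. By (F4), the factors are sums of objects $\Fc\tp V$, where $\Fc$ is a $G$-equivariant coherent sheaf on $F_t$ and $V$ is a restricted irreducible module. By d\'evissage, the Grothendieck group of $\mathcal C$ is a direct sum of copies of that of equivariant sheaves on $F_t$, one for each $V$.

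Let $\psi$ be the automorphism $e^\nu\mapsto e^{\nu/\ell}$ of $\C[\![\h]\!]$. It multiplies the component of degree $j$ by $\ell^{-j}$. Define a homomorphism from the Grothendieck group of $\mathcal C$ to $\mathcal H_{K'}$ by
$$
\tau_\ell(\Fc\tp V)=\tau(\Fc)\,\psi(\ch V).
$$
By (\ref{RR}) and (F4), we have $\tau_\ell(Y\tp V)=\tau_\ell(Y)\psi(\ch V)$ for all $Y\in\mathcal C$ and all finite-dimensional $G_\ve$-modules $V$. Moreover, $\lt\tau_\ell(Y)$ is the cycle of $Y$ as a sheaf on $G$.

\begin{propn}\label{RRroot}
The support of $A_\ve$ is the closure of $G\cdot\supp X_\ve$, and
$$
\tau_\ell(A_\ve)=\psi(\ch\St)^2\,\si_{K'}(\psi\,n_\xi).
$$
\end{propn}
\begin{proof}
An invariant ideal of $\C[G]$ that kills $X_\ve$ also kills every $R^i\Ind X_\ve$. The long exact sequence of multiplication by $\pi$ breaks into
$$
0\to(R^i\Ind X)_\ve\to R^i\Ind X_\ve\to\ker\bigl(\pi|_{R^{i+1}\Ind X}\bigr)\to0 .
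$$
By Lemma \ref{generic} and the Brauer--Nesbitt argument, $A_\ve$ is supported in the closure of $G\cdot\supp X_\ve$, and its class is $\sum(-1)^i[R^i\Ind X_\ve]$. The opposite inclusion of supports holds because $X_\ve$ is an $A_\ve$-module.

A $B_\ve$-equivariant finite $\C[tB_u]$-module has a finite resolution by equivariant graded free modules. Each of these is filtered by modules $\C[tB_u]\tp\C_\nu$, as one sees by splitting off a generator of maximal weight. So the class of $X_\ve$ is determined by its character. Define a linear map $I\colon\C[P]\to\mathcal H_{K'}$ by
$$
I(e^\nu)=\sum_i(-1)^i\,\tau_\ell\bigl(R^i\Ind(\C[tB_u]\tp\C_{\nu-(\ell-1)\rho})\bigr).
$$
By (\ref{Kpoly}), $\tau_\ell(A_\ve)=I(n_\xi\ch\St)$. It is therefore enough to prove that
\begin{equation}\label{Iformula}
I(f)=\psi(\ch\St)\,\si_{K'}(\psi f),\qquad f\in\C[P].
\end{equation}

Let $\C[P]^W$ act on $\mathcal H_{K'}$ through $\psi$. Both sides of (\ref{Iformula}) are linear over $\C[P]^W$, the left side by the tensor identity. They agree on $\C[\ell P]$, by (F4) and (\ref{RR}). Let $\mathfrak a\subset\C[P]^W$ be the maximal ideal of the identity. The algebra $\C[P]/\mathfrak a\C[P]$ is local and finite-dimensional. Since the $\ell$-th power map of $T$ is \'etale, $\C[\ell P]$ maps onto this algebra. By the Nakayama lemma, $\C[\ell P]$ generates the $\C[P]^W$-module $\C[P]$ after localization at $\mathfrak a$. The elements outside $\mathfrak a$ act invertibly on $\mathcal H_{K'}$, and (\ref{Iformula}) follows.
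\end{proof}

\section{Quantum conjugacy classes at roots of unity}

\begin{thm}\label{main}
Let $C$ be the conjugacy class of $su$, let $\xi$ be admissible for $C$, and let $A$ be the image of $\C_q[G]$ in $\End M(s,\xi)$ over $\C[z^{\pm1}]$. Let $\ve=z_0^m$ have odd order $\ell\geqslant1$. Put $t=x(z_0)^\ell$, and let $K$ and $K'$ be the centralizers of $s$ and $t$.
\begin{enumerate}
\item[(i)] The support of $A_\ve$ in $G$ is the closure of a single class $C_\ve$, and $\dim C_\ve=\dim C$. The semisimple part of $C_\ve$ is $t$, and its Springer representation is the $W_{K'}$-module generated by $\lt n_\xi$. The generic length of $A_\ve$ is $\kappa\,\ell^{\dim C}$, where $\lt\si_{K'}(n_\xi)=\kappa[\overline{C_\ve}]$.
\end{enumerate}
Suppose in addition that $z_0^\ell=1$, so that $t=s^\ell$.
\begin{enumerate}
\item[(ii)] Let $K$ be a Levi subgroup of $K'$, which is the case when $\ell$ is prime to the bad primes. Then the unipotent part of $C_\ve$ is induced from the class of $u$, and $\kappa=\delta$. In particular, if $K=K'$, then $C_\ve$ is the class of $(su)^\ell$ and $\kappa=1$.
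\item[(iii)] Let $C$ be closed and let $K$ not be a Levi subgroup of $K'$. Then the unipotent part of $C_\ve$ is induced from the orbit $O_0$ of the table, and $\kappa=\delta/a^2$.
\item[(iv)] Let $C$ be closed and $K=K'$. Then $A_\ve$ is a vector bundle of rank $\ell^{\dim C}$ on the class of $s^\ell$, and its fibre at $s^\ell$ is a matrix algebra. For $\ell=1$ this means $A_\ve=\C[C]$.
\end{enumerate}
\end{thm}

For a closed class one can take $\xi=\rho_K$ and $m=2$. Then (ii) and (iii) cover all roots of unity of odd order. By (i), the Springer representations of $C$ and $C_\ve$ generate the same $W$-module, so the two classes lie in one stratum in the sense of \cite{Lu2}.

\begin{proof}
We first check the hypothesis of Proposition \ref{oneorbit}. Put $x_0=x(z_0)$. For $\al\in R_{K'}$, the number $\al(x_0)$ is an $\ell$-th root of unity. Prescribing values on the simple roots of $K'$, we find a rational weight $\nu$, integral for $K'$, such that $\al(x_0)=\ve^{2(\nu,\al)}$ for all $\al\in R_{K'}$. On the other hand, $\al(x_0)=\al(s)\ve^{2(\xi,\al)}$ for every root $\al$ with $(\xi,\al^\vee)\in\Z$. It follows that $R_\xi\subset R_{K'}$, and that $R_\xi$ is the integral root system of $\xi'=(\xi-\nu)/\ell$ in $R_{K'}$.

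Hence $\si_{K'}(n_\xi)=\kappa[\overline{C_\ve}]+\dots$ for a class $C_\ve\subset F_t$ of dimension $2r-2b=2d$, where the dots stand for terms of higher degree. Since $\dim\St=\ell^r$, Proposition \ref{RRroot} gives
$$
\tau_\ell(A_\ve)=\ell^{2r}\ell^{-2b}\kappa\,[\overline{C_\ve}]+\dots=\kappa\,\ell^{2d}\,[\overline{C_\ve}]+\dots .
$$
So $\supp A_\ve$ has dimension at most $2d$, and $C_\ve$ is the only class of dimension $2d$ that it can contain.

Take a component of $\supp X_\ve$. It has dimension $d$ by Lemma \ref{pure}, and a dense subset of it lies in one class $C'\subset\supp A_\ve$. Then $\dim C'=2\dim(C'\cap tB_u)\geqslant2d$. Therefore $C'=C_\ve$ and $\kappa>0$. As this holds for every component, $\supp A_\ve=\overline{C_\ve}$ by Proposition \ref{RRroot}. The components of $\supp X_\ve$ are closures of components of $C_\ve\cap tB_u$. So $\lt n_\xi$ lies in the Springer representation of $C_\ve$, by Lemma \ref{pure}. For $z_0=1$ we have $C_\ve=C$ by admissibility, whence $2d=\dim C$. This proves (i).

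Parts (ii) and (iii) now follow from Proposition \ref{kappa}.

In case (iv) the class $C_\ve$ is closed. Filter $A_\ve$ by the powers of the ideal of $C_\ve$. The factors are vector bundles on $C_\ve$, being extensions of equivariant sheaves on a homogeneous space. Their ranks add up to $\ell^{\dim C}$. The rank of the top factor is the dimension of the fibre at $t$. This fibre is a non-zero algebra, and its irreducible modules have dimension at least $\ell^{\frac12\dim C}$ by Lemma \ref{twist}(b). So it is a matrix algebra of that size, and the other factors vanish.
\end{proof}

\begin{corollary}\label{counter}
Take a row of the table, let $G$ be of the type given in its first column, and let $\ell$ be an odd multiple of $p$. Then the De Concini--Kac algebra $\U_\ve$ has an irreducible module over the unipotent class $O_0$ of dimension at most
$$
\frac1a\,\ell^{\frac12\dim O_0}.
$$
Thus the De Concini--Kac--Procesi conjecture fails in types $F_4$, $E_6$, $E_7$, $E_8$ when $3\mid\ell$, and in type $E_8$ when $5\mid\ell$.
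\end{corollary}
\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. We have $2p\gm\in Q$, so we may put $s=\zeta^{2p\gm}$. Then $R_K$ is the integral root system of $\gm$, and $s^\ell=1$. Apply Theorem \ref{main}(iii) with $\xi=\rho_K$ and $m=2$. Here $L=K'=G$, so $C_\ve=O_0$ and $\kappa=a^{-2}$. Near $O_0$ the sheaf $A_\ve$ is filtered by vector bundles on $O_0$. Its fibre at a point of $O_0$ in the big cell is therefore a non-zero algebra of dimension at most $a^{-2}\ell^{\dim O_0}$. This fibre is a quotient of $\U_\ve$, and any irreducible module over it satisfies the bound.
\end{proof}

For example, in type $F_4$ with $\ell=3$ there is a module of dimension at most $3^{17}$ over a class of dimension $36$.

\section{Defining relations for closed classes of $SO_q(N)$}

Let $G=\mathrm{Spin}(N)$, $N\geqslant5$. Let $V=\C^N$, with highest weight $\omega$, and put $\Q=\Q_V$. Let $\theta$ be the involution of $\C_q[G]$ that changes the sign of the matrix coefficients of spinorial modules. Its fixed subalgebra is $\C_q[SO(N)]$, which is Noetherian. On $\C[G]\subset\C_\ve[G]$, the involution is the translation by the non-trivial element $\mathsf z$ of the kernel of $G\to SO(N)$.

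Take $s\in T$ such that neither $1$ nor $-1$ is an eigenvalue of multiplicity $2$ on $V$. This includes all classes of \cite{M3}. Each eigenspace $V_c$ of $s$ is then an irreducible $K$-module. Let $\nu_c$ be its highest weight. Take a rational $\xi\in\rho_K+R_K^\perp$ and put
$$
\mu_c=\nu_c(x)\,q^{(\nu_c,\nu_c)-(\omega,\omega+2\rho)} .
$$
Let $J$ be the ideal of $\C_q[SO(N)]\tp\C[z^{\pm1}]$ generated by the relations
\begin{equation}\label{rel}
\prod_c(\Q-\mu_c)=0,\qquad\quad \Tr_q\Q_Y=(\ch Y)(x).
\end{equation}
Here $c$ runs over the eigenvalues of $s$, and $Y$ runs over the Weyl modules of $SO(N)$.

The highest weights of \cite{M3} are of this form, with $m=4$. For them the $\mu_c$ are the roots of the minimal polynomial found there; for odd $N$, the parameter $q$ of \cite{M3} is our $q^2$. The case $\ell=1$ of the next theorem is the presentation of \cite{M3}, with the central character written through the traces in all modules $Y$ rather than the traces of powers of $\Q$.

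\begin{thm}\label{relations}
Let $z_0$ be a root of unity of odd order $\ell\geqslant1$ prime to $m$. Suppose that distinct eigenvalues of $s$ have distinct $\ell$-th powers. Then, over the local ring at $z_0$, the ideal $J$ is the annihilator of $M$ in $\C_q[SO(N)]$. The quotient by $J$ is flat over this ring. Its fibre is a vector bundle of rank $\ell^{\dim C}$ on the class of $s^\ell$ in $SO(N)$.
\end{thm}
\begin{proof}
The module $\mathsf L(\xi)$ is one-dimensional. By Proposition \ref{char}, the composition factors of $V\tp M$ are the modules $M(s,\xi+\nu_c)$, each taken once. By (\ref{triang}) and (\ref{eigen}), $J$ annihilates $M$.

Under our hypothesis $t=s^\ell$ has centralizer $K$. Put $A'=\Oc/J\Oc$. The main task is to show that the surjection $A'_\ve\to A_\ve$ is an isomorphism after completion at $t$. For $\ell=1$, restrict the first relation in (\ref{rel}) to the slice $s\exp\kk$. Near $s$ it forces the element of $\kk$ to vanish on each $V_c$, so it defines the reduced class. In Steps 1--3 we assume $\ell>1$. By Lemma \ref{twist}(c), twists of $A'_\ve$-modules are again $A'_\ve$-modules.

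\smallskip
{\em Step 1. An irreducible $A'_\ve$-module at $t$ has parameter $x$.}
Fix an eigenvalue $c$, and list the weights of $V_c$ in decreasing order. Let $\gm_1,\dots,\gm_n$ be all of them if $c\ne\pm1$, and the first $\lfloor\frac12\dim V_c\rfloor$ of them otherwise. Their sum is dominant for $K$. So some $w\in W$ with $wR_K^+\subset R^+$ makes this sum dominant for $G$. Replacing $(s,\xi)$ by $(ws,w\xi)$ does not change (\ref{rel}). By Lemma \ref{twist}(a) we may therefore assume that the weight vectors $w_1,\dots,w_n$ of $\gm_1,\dots,\gm_n$ span a $B_q$-submodule $V'\subset V$.

On a Verma module with parameter $x'$ and highest vector $y$ we have
\begin{equation}\label{partial}
\prod_{j=1}^n\bigl(\Q-\gm_j(x')\,q^{-2(\rho,\omega)}\bigr)\,(V'\tp y)=0 .
\end{equation}
For generic $q$ and $x'$ this follows from (\ref{eigen}), because the tensor product splits into Verma modules. The identity is polynomial in $q$ and in the highest weight, so it holds over any commutative ground algebra.

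Let $Y$ be an $A'_\ve$-module at $t$. Let $Y_0\subset Y$ be a $\U^0$-stable subspace that is killed by all $\bar e_\al$ and has a single generalized weight, with parameter $x'$. Then $x'^\ell=t$. By (\ref{partial}), all eigenvalues of $\Q$ on $\C[\Q](V'\tp Y_0)$ have $\ell$-th power $c^\ell$. The only root of the polynomial in (\ref{rel}) with this property is $\mu_c$, and it is simple. So $\Q=\mu_c$ on $V'\tp Y_0$, and (\ref{triang}) gives
\begin{equation}\label{scalar}
k_{2\gm_j}=\mu_c\quad\mbox{on }Y_0,\qquad j=1,\dots,n .
\end{equation}
Thus $\gm_j(x')=\mu_cq^{2(\rho,\gm_j)}$. This equals $\gm_j(x)$, because $\gm_1=\nu_c=\omega$ and the roots $\gm_j-\gm_{j+1}$ are simple for both $K$ and $G$.

Return to the original $s$. As $c$ varies, the $\gm_j$ span the weight lattice of $SO(N)$. So the parameter of an irreducible module is $x$ or $\mathsf zx$. Its $\ell$-th power is $t$ and $\ell$ is odd, so it is $x$. Hence $A'_\ve$ has a unique irreducible module $E$ supported at $t$.

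The same argument applies at every point of $Wt$. Let $\al$ be a simple root with $\al(wt)=1$, and let $y$ be the highest vector of $E^w$. Since $\al$ is then simple for the centralizer of $wt$, we get $k_\al^2y=y$. Therefore
\begin{equation}\label{fzero}
f_\al y=0 .
\end{equation}

\smallskip
{\em Step 2. Self-extensions of $E$.}
The space $\Ext^1_{A'_\ve}(E,E)$ is graded by $Q$. A class of degree $\nu$ is represented by a graded extension $Y$ in which the highest degree of the quotient exceeds that of the submodule by $\nu$. Suppose that $Y$ does not split.

If $\nu=0$, apply (\ref{scalar}) to the top components of the twists of $Y$. These components generate the twists, so $\U^0$ acts semisimply on $Y$. Then any highest vector outside the submodule generates a complement, a contradiction.

So $\nu\ne0$. The twist $Y^w$ is a non-split extension of degree $w\nu$. If $w\nu\notin\pm Q^+$, the highest vector of the quotient lifts to a singular vector that generates a complement. Hence $w\nu\in\pm Q^+$ for all $w$. Both signs occur, since $\sum_ww\nu=0$. So for some $w$ and some simple root $\al$ we have $w\nu\in Q^+$ and $s_\al w\nu\in-Q^+$. This forces $w\nu=j\al$ with $j>0$.

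The module $Y^w$ is generated by its highest vector $y$, and $f_\al^jy$ is the highest vector of the submodule. Comparing the eigenvalues of $\U^0$ gives $\ell\mid j$. For $i<j$, the vector $f_\al^iy$ has non-zero image in the quotient $E^w$, on which $f_\al^\ell$ vanishes. Therefore $j=\ell$, and $f_\al y$ has non-zero image in $E^w$. By (\ref{fzero}), $\al(wt)\ne1$.

We conclude that $\Ext^1_{A'_\ve}(E,E)$ lives in the degrees $\ell\beta$ with $\beta\in R\setminus R_K$. In each such degree, a fixed element of the maximal ideal of $Z_0$, a twist of $f_\al^\ell$, acts non-trivially on every non-split extension. Its action is an injective linear functional on that component. In particular, $\dim\Ext^1_{A'_\ve}(E,E)\leqslant\dim C$.

\smallskip
{\em Step 3. The completion at $t$.}
By Step 1, the completion of $A'_\ve$ is a matrix algebra over a complete local ring $\Lambda$. The space $\mathrm{rad}\,\Lambda/\mathrm{rad}^2\Lambda$ is dual to $\Ext^1_{A'_\ve}(E,E)$. By Step 2, it is spanned by at most $\dim C$ central elements. So $\Lambda$ is a quotient of a commutative power series ring in $\dim C$ variables. By Theorem \ref{main}(iv), $\Lambda$ maps onto the completed local ring of $C_\ve$ at $t$, which is regular of dimension $\dim C$. This map is therefore an isomorphism, as required.

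\smallskip
{\em Step 4. Conclusion.}
Now let $\ell\geqslant1$. The support of the kernel of $A'_\ve\to A_\ve$ is closed and invariant, and it does not contain $t$. So it does not meet $F_t$. The Frobenius pull-back of a character of $SO(N)$ is an integral combination of the $q$-traces in (\ref{rel}). Hence $A'_\ve$ is supported on $F_t\cup\mathsf zF_t$. As $A'_\ve$ carries the involution $\theta$, it is a vector bundle of rank $\ell^{\dim C}$ on $C_\ve\cup\mathsf zC_\ve$. Its $\theta$-invariant part is a bundle of the same rank on the class in $SO(N)$, and this part embeds in $A_\ve$.

We have $(A')^\theta=\Oc^\theta/J$. Let $\mathcal K$ be the kernel of the map from this algebra to $\End(M)$. By the embedding just obtained, $\mathcal K$ lies in $\pi(A')^\theta$. Since $\End(M)$ is torsion free, $\mathcal K=\pi\mathcal K$.

Take $z_0=1$ first. The invariants of $\Oc^\theta$ are then spanned by the $q$-traces, so the invariants of $\Oc^\theta/J$ are scalars. This algebra is Noetherian and splits into isotypic components. By Hilbert's argument, each component is finite over the invariants. The Nakayama lemma gives $\mathcal K=0$. In particular, $J$ is the annihilator over $\F$.

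For any other $z_0$, it follows that $\mathcal K$ is a torsion ideal. It is finitely generated, so it is killed by a power of $\pi$. Together with $\mathcal K=\pi\mathcal K$ this gives $\mathcal K=0$. The quotient by $J$ is thus torsion free, and hence flat.
\end{proof}

\begin{remark}
The proof shows that $J$ is the annihilator over $\F$. By Noetherianity, it is the annihilator near all but finitely many values of $z$, resonant or not.

Still, the hypothesis of Theorem \ref{relations} cannot be omitted. Take $\xi=\rho_K$. Let $c_1\neq c_2^{\pm1}$ be eigenvalues different from $\pm1$ with $c_1^\ell=c_2^\ell$, and let their multiplicities satisfy $n_1>n_2+\ell$. Change these multiplicities, and those of the inverse eigenvalues, to $n_1-\ell$ and $n_2+\ell$. At $q=\ve$ this changes neither the $\mu_c$ nor the class of $x$ in $SO(N)$, so the relations (\ref{rel}) stay the same. But the new class has larger dimension. By Theorem \ref{main}(i), the relations then define a sheaf whose support has dimension greater than $\dim C$, so they do not generate the annihilator of $M$.
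\end{remark}

\end{document}
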